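\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\sloppy
\title[Contractive inequalities on bounded symmetric domains]
{Contractive Hardy--Littlewood inequalities on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the contractive Hardy--Littlewood inequality from the disc to irreducible bounded symmetric domains of any rank, with every weight sharp. It holds for all $0<p\le 2$ on the domains of rectangular and symmetric matrices, and in a range containing $0<p\le1$ on every domain. We also show that all critical embeddings of Hardy spaces into weighted Bergman spaces on these domains are contractions.
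\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Hardy and Littlewood, the Taylor coefficients of a function $f(z)=\sum a_nz^n$ from the Hardy space $H^p$ of the disc, $0<p\le2$, satisfy $\sum |a_n|^2(n+1)^{1-2/p}\le C_p\|f\|_p^2$. Kulikov \cite{K1} found a contractive version of this estimate: for some $\eps_p>0$,
\begin{equation}\label{first}
|a_0|^2+\frac p2|a_1|^2+\eps_p\sum_{n=2}^\infty\frac{|a_n|^2}{(n+1)^{2/p-1}}\le\|f\|_p^2 .
\end{equation}
Later \cite{K2} he obtained the sharp weights for all $n$. They had been conjectured in \cite{BOSZ} and were known for integer $2/p$ from the work of Carleman and Burbea \cite{Bu}. We write $(x)_n=x(x+1)\cdots(x+n-1)$.

\begin{theorem}[\cite{K2}]\label{disc}
If $0<p\le2$ and $f(z)=\sum a_nz^n\in H^p$, then $\displaystyle\sum_{n=0}^\infty\frac{(1)_n}{(2/p)_n}|a_n|^2\le\|f\|_p^2$.
\end{theorem}

In the disc this theorem has since been extended to the Dirichlet range \cite{Ll,BKSZ} and made stable \cite{Me}. Its proof applies the hyperbolic isoperimetric inequality to the level sets of $|f|^p(1-|z|^2)$. Li and Su \cite{LS} carried the argument over to the ball of $\C^d$, assuming the isoperimetric inequality in complex hyperbolic space, and a proof of that inequality is given in a recent preprint of Kalaj \cite{Ka}. On a symmetric domain of higher rank this method loses sharpness, because already for $f=1$ the length of the invariant gradient varies along the level sets. Some embeddings with unspecified constants are known there, see \cite{BST}. In this paper we prove sharp inequalities in every rank, without using isoperimetry.

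Let $\Omega\subset\C^d$ be an irreducible bounded symmetric domain in its standard circular realization, with rank $r$ and characteristic multiplicities $a,b$ (for the ball, $r=1$, $a=2$, $b=d-1$). Put
\[
\theta=\frac a2,\qquad \alpha=\frac dr=1+b+(r-1)\theta,\qquad \gamma=2+b+(r-1)a .
\]
Let $K$ be the identity component of the group of linear automorphisms of $\Omega$, let $\sigma$ be the $K$-invariant probability measure on the Shilov boundary $S$, and let $h(z,w)$ be the Jordan triple determinant. The space $H^p(\Omega)$ is defined by $\|f\|_p^p=\sup_{\rho<1}\int_S|f(\rho\zeta)|^pd\sigma(\zeta)<\infty$. Under $K$ the polynomials split into irreducible subspaces $\mathcal P_\m$, indexed by the integer sequences $\m=(m_1\ge\dots\ge m_r\ge0)$, and the Taylor series of $f$ splits accordingly as $f=\sum f_\m$. We set
\[
(\nu)_\m=\prod_{j=1}^r\bigl(\nu-(j-1)\theta\bigr)_{m_j}.
\]
A good example to keep in mind is the set of $n\times n$ matrices of operator norm less than $1$. There $r=\alpha=n$, $a=2$, $S=U(n)$, $h(z,w)=\det(I-zw^*)$, and $\sum f_\m$ is the Peter--Weyl expansion.

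\begin{theorem}\label{main}
Let $p_\Omega=\min\bigl(2,\frac{4d}{ar^2}\bigr)$ and $0<p\le p_\Omega$. Then every $f\in H^p(\Omega)$ satisfies
\begin{equation}\label{HL}
\sum_\m\frac{(\alpha)_\m}{(2\alpha/p)_\m}\,\|f_\m\|_2^2\le\|f\|_p^2 .
\end{equation}
For $p<p_\Omega$ equality holds if and only if $f=c\,h(\cdot,w)^{-2\alpha/p}$ with $c\in\C$, $w\in\Omega$.
\end{theorem}

For $d=1$ this is Theorem \ref{disc}, which contains \eqref{first}. When $w$ is a nonzero multiple of a point of $S$, all components of the extremal function are nonzero, so none of the weights can be increased.

We have $p_\Omega=2$ exactly when $a\le2+2b$. Thus the whole range $0<p\le2$ is covered for rectangular matrices (including the ball), symmetric matrices, skew-symmetric matrices of odd order and the exceptional domain of dimension $16$. For skew-symmetric matrices of order $2r\ge4$, Lie balls of dimension $d\ge5$ and the exceptional domain of dimension $27$, the number $p_\Omega$ equals $2-\frac1r$, $\frac d{d-2}$ and $\frac32$, respectively. For these domains we have not been able to decide whether \eqref{HL} holds when $p_\Omega<p<2$.

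For Bergman spaces there are no exceptions. The weight $h(z,z)^{\nu-\gamma}$ is integrable over $\Omega$ precisely when $\nu>\gamma-1$. Let $\mu_\nu$ be the probability measure with density proportional to it, and put $\|f\|_{q,\nu}^q=\int_\Omega|f|^qd\mu_\nu$.

\begin{theorem}\label{bergman}
Let $0<p<q<\infty$ and $\nu=q\alpha/p>\gamma-1$. Then every $f\in H^p(\Omega)$ satisfies
\[
\|f\|_{q,\nu}\le\|f\|_p ,
\]
with equality if and only if $f=c\,h(\cdot,w)^{-2\alpha/p}$ with $c\in\C$, $w\in\Omega$.
\end{theorem}

Letting $p\to2$ in Theorem \ref{main}, we get the Wehrl entropy inequality for the scalar holomorphic discrete series of $SU(r,n)$ and of the real symplectic and metaplectic groups. For $SU(1,1)$ see \cite{LiSo,K2}. In higher rank, Wehrl-type norm inequalities with even integer exponents were proved in \cite{HZ}.

\begin{corollary}\label{wehrl}
Let $N>\gamma-1$. Assume that either $\Omega$ is the domain of $r\times n$ matrices and $N$ is an integer, or $\Omega$ is the domain of symmetric $r\times r$ matrices and $2N$ is an integer. Then $\|f\|_{2,2N/p}\le\|f\|_{p,N}$ for all holomorphic $f$ and $0<p\le2$. Moreover, among the holomorphic functions with $\|f\|_{2,N}=1$ the entropy
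\[
W(f)=-\int_\Omega|f(z)|^2\log\bigl(|f(z)|^2h(z,z)^N\bigr)\,d\mu_N(z)
\]
is minimal for $f=1$.
\end{corollary}

Both theorems are proved by one argument. We move the centre of mass of an extremal function to the origin and test the second variation with the coordinate functions. This idea goes back to Hersch \cite{He}, and our model is its use by Frank and Lieb \cite{FL} on the Heisenberg group; a second variation of this kind is also applied to the perimeter in \cite{Ka}. In our situation it is not clear beforehand that extremal functions exist, or even that the best constant is finite. We get around this by showing that a weak form of the inequality, with a small loss, implies the sharp one (Theorem \ref{improve}). After that $p$ can be increased step by step.

\section{Standard facts and notation}

In this section we list the results that we use without proof. For the first three items see \cite{Lo,FK,Ar,HM}.

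\smallskip
(i) There are orthonormal vectors $e_1,\dots,e_r$ such that each $z\in\C^d$ can be written as $z=k\sum\sqrt{t_j}\,e_j$ with $k\in K$ and uniquely determined $t_1\ge\dots\ge t_r\ge0$. The group $K$ is unitary and can multiply the $e_j$ by arbitrary independent unimodular numbers. We have
\[
|z|^2=\sum t_j,\qquad \Omega=\{t_1<1\},\qquad S=\{t_1=\dots=t_r=1\},\qquad h(z,z)=\prod(1-t_j).
\]
In particular $|\zeta|^2=r$ on $S$. The Lebesgue measure is a constant multiple of $\prod_jt_j^b\prod_{i<j}(t_i-t_j)^a\,dt\,dk$. The function $h(z,w)=1-\langle z,w\rangle+\dots$ is a polynomial in $z,\bar w$ whose terms have bidegree $(j,j)$, $0\le j\le r$. It has no zeros on $\overline\Omega\times\Omega$.

\smallskip
(ii) For $\nu>(r-1)\theta$ the norm
\begin{equation}\label{FK}
\|f\|_{2,\nu}^2=\sum_\m\frac{(\alpha)_\m}{(\nu)_\m}\|f_\m\|_2^2
\end{equation}
defines a Hilbert space $\mathcal H_\nu$ with reproducing kernel $h(z,w)^{-\nu}$. We have $\mathcal H_\alpha=H^2$, and for $\nu>\gamma-1$ the norm \eqref{FK} is that of $L^2(\mu_\nu)$. In particular $\int|z|^2d\mu_\nu=d/\nu$.

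\smallskip
(iii) A function $f\in H^p$ has radial limits almost everywhere on $S$, and $\|f\|_p$ is their norm in $L^p(\sigma)$. For $w\in\Omega$ let $\phi_w$ be the geodesic symmetry exchanging $0$ and $w$. It is an involution, holomorphic near $\overline\Omega$, it preserves $S$, and
\begin{equation}\label{cocycle}
h(\phi_w(z),\phi_w(v))=\frac{h(w,w)h(z,v)}{h(z,w)h(w,v)} .
\end{equation}
When $\nu/q=\alpha/p$, the involution
\[
U_wf=h(w,w)^{\alpha/p}\,h(\cdot,w)^{-2\alpha/p}\,f\circ\phi_w
\]
preserves both $\|f\|_p$ and $\|f\|_{q,\nu}$. If in addition $\nu>\gamma-1$, then $\phi_w$ carries $|f|^qd\mu_\nu$ to $|U_wf|^qd\mu_\nu$. From $|U_wf(0)|\le\|U_wf\|_p$ we get, for every $p>0$,
\begin{equation}\label{point}
|f(w)|^ph(w,w)^\alpha\le\|f\|_p^p .
\end{equation}

\smallskip
(iv) Let $M_1,\dots,M_d$ be the operators of multiplication by orthonormal coordinates $z_1,\dots,z_d$ on $\mathcal H_\nu$. They are bounded, and $\sum M_i^*M_i$ acts on $\mathcal P_\m$ as the scalar
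\begin{equation}\label{tau}
\tau(\m)=\sum_{j=1}^rc_j\,\frac{\alpha+x_j}{\nu+x_j},\qquad x_j=m_j-(j-1)\theta,\qquad c_j=\prod_{k\ne j}\Bigl(1+\frac\theta{x_j-x_k}\Bigr).
\end{equation}
This formula was proved for $r=2$ and conjectured in general in \cite{GKP}, and was proved by Upmeier \cite{Up}.

\smallskip
(v) The FKG inequality \cite{KR}: if a probability density $\omega$ on $(0,1)^r$ satisfies $\omega(t\vee t')\omega(t\wedge t')\ge\omega(t)\omega(t')$, then $\int FG\omega\ge\int F\omega\int G\omega$ for all nonnegative $F,G$ that are nondecreasing in each variable. Here $\vee$ and $\wedge$ are the coordinatewise maximum and minimum.

\smallskip
In Sections \ref{sgap}--\ref{sproof} we treat two cases together.
\begin{enumerate}
\item[(A)] $q=2$, $\nu_*=\max(\alpha,r\theta)$, the norm $\|\cdot\|_{2,\nu}$ is given by \eqref{FK}, and $Q(g)=\sum_i\|z_ig\|_{2,\nu}^2$.
\item[(B)] $q>0$ is fixed, $\nu_*=\gamma-1$, and $Q(g)=\int_\Omega|z|^2|g|^qd\mu_\nu$.
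\end{enumerate}
Unless stated otherwise, $\nu>\nu_*$ and $p=p(\nu)=q\alpha/\nu$. Since $\nu_*\ge\alpha$, we have $p<q$.

In case (B) we will use the averages
\[
V_g(t)=\int_K\Bigl|g\Bigl(k\sum\sqrt{t_j}\,e_j\Bigr)\Bigr|^qdk,\qquad t\in(0,1)^r .
\]
They are nondecreasing in each $t_j$, because $|g|^q$ is plurisubharmonic and $K$ rotates the $e_j$ independently. Hence $V_g\le\|g\|_q^q$. This bound in case (B), and \eqref{FK} in case (A), give
\begin{equation}\label{trivial}
\|g\|_{q,\nu}\le\|g\|_q .
\end{equation}

\section{Functions with a small second moment}\label{sgap}

We have $Q(1)=d/\nu$. In this section we estimate the functions whose second moment $Q$ is not much larger.

\begin{lemma}\label{gap}
There is a continuous function $\eta:(\nu_*,\infty)\to(0,1)$, with a positive limit at infinity, that has the following property. If $0\le\eps<\eta(\nu)$, and $g\in H^p$ satisfies $\|g\|_{q,\nu}=1$ and $Q(g)\le d/\nu+\eps$, then
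\[
1\le C_\nu(\eps)\|g\|_p .
\]
Here $C_\nu(\eps)<\infty$ does not depend on $g$, and $C_\nu(\eps)\to1$ as $\eps\to0$. If $\eps=0$, then $g$ is constant.
\end{lemma}

\begin{proof}
\emph{Case (A).} The numbers $x_j$ in \eqref{tau} are distinct, so we have the partial fraction expansion
\[
\prod_{k=1}^r\Bigl(1+\frac\theta{y-x_k}\Bigr)=1+\theta\sum_{j=1}^r\frac{c_j}{y-x_j}.
\]
Letting $y\to\infty$ we find $\sum c_j=r$. Taking $y=-\nu$ we then get
\[
\tau(\m)=r-(\nu-\alpha)\sum_j\frac{c_j}{\nu+x_j}=r-\frac{\nu-\alpha}\theta\bigl(1-\Pi(\m)\bigr),\qquad
\Pi(\m)=\prod_{k=1}^r\Bigl(1-\frac\theta{\nu+x_k}\Bigr).
\]
Since $\nu>r\theta$, the $k$-th factor of $\Pi$ is positive and increases with $m_k$. For $\m=0$ the product telescopes to $\Pi(0)=(\nu-r\theta)/\nu$, and $\tau(0)=d/\nu$. Therefore
\[
\Pi(\m)\ge\Pi(m_1,0,\dots,0)=\Pi(0)\Bigl(1+\frac{\theta m_1}{(\nu-\theta)(\nu+m_1)}\Bigr),
\]
that is,
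\begin{equation}\label{taugap}
\tau(\m)\ge\frac d\nu+\eta(\nu)\frac{m_1}{\nu+m_1},\qquad \eta(\nu)=\frac{(\nu-\alpha)(\nu-r\theta)}{\nu(\nu-\theta)} .
\end{equation}
By (iv), $Q(g)=\sum\tau(\m)\|g_\m\|_{2,\nu}^2$. So for each $n\ge1$ our assumption gives
\[
1-\frac{\eps}{\eta(\nu)}\cdot\frac{\nu+n}{n}\le\sum_{m_1<n}\|g_\m\|_{2,\nu}^2 .
\]
The right-hand side involves finitely many Taylor coefficients of $g$. By \eqref{point} and the Cauchy estimates it is at most $B_n\|g\|_p^2$ with $B_n$ independent of $g$. For large $n$ the left-hand side is positive, which gives a finite $C_\nu(\eps)$. For $n=1$ the right-hand side is $|g(0)|^2\le\|g\|_p^2$, which gives $C_\nu(\eps)\to1$. If $\eps=0$, then $|g(0)|\ge\|g\|_{2,\nu}$, so $g$ is constant.

\emph{Case (B).} By (i), the distribution of $(t_1,\dots,t_r)$ under $\mu_\nu$ has the density
\[
\omega(t)=c\prod_jt_j^b(1-t_j)^{\nu-\gamma}\prod_{i<j}(t_i-t_j)_+^a .
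\]
Each factor satisfies the lattice condition in (v). For factors depending on one variable it is an equality. For the others it follows from
\[
(x-y')(x'-y)-(x-y)(x'-y')=(x-x')(y'-y)\ge0,\qquad x\ge x'>y'\ge y .
\]
Let $0<\rho<1$, $\chi=(\rho-t_1)_+$ and $I_\nu(\rho)=\int\chi\,d\mu_\nu>0$. Applying (v) to the nondecreasing functions $V_g$ and $\sum t_j+\chi$ we obtain
\[
Q(g)+\int\chi|g|^qd\mu_\nu\ge\frac d\nu+I_\nu(\rho).
\]
Together with \eqref{point} this yields
\[
1-\frac\eps{I_\nu(\rho)}\le\sup_{t_1(z)\le\rho}|g(z)|^q\le(1-\rho)^{-r\nu}\|g\|_p^q .
\]
So we may take $\eta(\nu)=I_\nu(1/2)$, which is continuous and lies between $\frac12-\frac d\nu$ and $\frac12$. Letting $\rho\to0$ slowly as $\eps\to0$, we get $C_\nu(\eps)\to1$. If $\eps=0$, then $|g(0)|^q\ge1=\int|g|^qd\mu_\nu$. The measure $\mu_\nu$ is circular, and the integral means of a nonconstant function of one variable increase strictly. Hence $g$ is constant on almost every complex line through $0$, and so it is constant.
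\end{proof}

Inequality \eqref{taugap} is the only place where we need $\nu>r\theta$. If $\alpha<\nu<r\theta$, the same computation gives $\tau(1,0,\dots,0)<\tau(0)$, and this is why our proof stops at $p_\Omega$.

\section{The second variation}

In this section we show that an extremal function, after a suitable automorphism, has a small second moment. The automorphism comes from the following lemma.

\begin{lemma}\label{centre}
Let $\lambda$ be a probability measure on $S$ that is absolutely continuous with respect to $\sigma$. Then $\int_S\phi_w\,d\lambda=0$ for some $w\in\Omega$.
\end{lemma}

\begin{proof}
Put $L(w,\zeta)=\log\bigl(h(w,w)/|h(\zeta,w)|^2\bigr)$ and $E(w)=\int L(w,\zeta)\,d\lambda(\zeta)$. We claim that $E(w)\to-\infty$ as $\delta=1-\sqrt{t_1(w)}\to0$.

For $\zeta\in S$ the polynomial $\xi\mapsto h(\xi\zeta,w)=h(\zeta,\bar\xi w)$ has no zeros as long as $\bar\xi w\in\Omega$. So it equals $\prod_{j=1}^r(1-\beta_j\xi)$ with $|\beta_j|\le1-\delta$. In particular $|h(\zeta,w)|\ge\delta^r$. For $0<\eps<1$, each factor is smaller than $\eps$ in modulus on an arc of the circle $|\xi|=1$ of normalized length at most $\eps$. Since $\sigma$ is invariant under $\zeta\mapsto\xi\zeta$, it follows that
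\[
\sigma\{\zeta:|h(\zeta,w)|<\eps^r\}\le r\eps .
\]
By absolute continuity we can fix $\eps$, independent of $w$, so that this set has $\lambda$-measure at most $\frac1{4r}$. As $h(w,w)\le2\delta$, we get
\[
E(w)\le\log(2\delta)+2r\log\frac1\eps+\frac12\log\frac1\delta,
\]
which proves the claim.

Thus $E$ attains its maximum at some $w\in\Omega$. By \eqref{cocycle}, $L(\phi_w(v),\zeta)=L(v,\phi_w(\zeta))+L(w,\zeta)$. Hence, as $v\to0$,
\[
0\ge E(\phi_w(v))-E(w)=2\Re\Bigl\langle\int\phi_w\,d\lambda,\,v\Bigr\rangle+O(|v|^2),
\]
and the integral must vanish.
\end{proof}

\begin{lemma}\label{variation}
Let $0\le s\le1$, $f\in H^p$ and $\|f\|_{q,\nu}=1$. If $s>0$, let also $f\in H^q$. Suppose that
\begin{equation}\label{extremal}
\|\Psi f\|_{q,\nu}^p\le(1-s)\frac{\|\Psi f\|_p^p}{\|f\|_p^p}+s\,\frac{\|\Psi f\|_q^p}{\|f\|_q^p}
\end{equation}
for all $\Psi$ holomorphic near $\overline\Omega$. Then $Q(U_wf)\le d/\nu+rs$ for some $w\in\Omega$.
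\end{lemma}

When $s=0$, all terms with the factor $s$ are to be omitted, both here and in the proof.

\begin{proof}
Consider the probability measures $d\lambda_p=|f|^pd\sigma/\|f\|_p^p$ and $d\lambda_q=|f|^qd\sigma/\|f\|_q^q$. Choose $w$ by Lemma \ref{centre} for $\lambda=(1-s)\lambda_p+s\lambda_q$, and let $\psi_1,\dots,\psi_d$ be the coordinates of $\phi_w$. Put
\begin{align*}
A_i&=\langle\psi_if,f\rangle_{\mathcal H_\nu},& D_i&=\|\psi_if\|_{2,\nu}^2&&\text{in case (A)},\\
A_i&=\int\psi_i|f|^qd\mu_\nu,& D_i&=\int|\psi_i|^2|f|^qd\mu_\nu&&\text{in case (B)}.
\end{align*}
By (iii) and the identity $\psi_if=U_w(z_iU_wf)$, these numbers are finite and $\sum D_i=Q(U_wf)$.

We take $\Psi=1+\xi\psi_i$ with small $\xi\in\C$. In case (A) we expand the square of the norm, and in case (B) we use
\[
|1+x|^q=1+q\Re x+\frac{q^2}4|x|^2+\frac{q(q-2)}4\Re (x^2)+O(|x|^3).
\]
Raising the result to the power $p/q$, we get in both cases
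\begin{equation}\label{expansion}
\|\Psi f\|_{q,\nu}^p=1+p\Re(\xi A_i)+\frac p4\bigl(qD_i-(q-p)|A_i|^2\bigr)|\xi|^2+\Re(c\,\xi^2)+O(|\xi|^3)
\end{equation}
for some $c\in\C$. The two quotients in \eqref{extremal} have expansions of the same form. For the second one, $A_i$ and $D_i$ are replaced by $\int\psi_i\,d\lambda_q$ and $\int|\psi_i|^2d\lambda_q$. For the first one we use $\lambda_p$ instead and also replace $q$ by $p$.

Comparing the linear terms in \eqref{extremal} gives $A_i=\int\psi_i\,d\lambda=0$. Now we average \eqref{extremal} over $\arg\xi$ and compare the coefficients of $|\xi|^2$. Dropping the nonpositive term $-s(q-p)|\int\psi_i\,d\lambda_q|^2$ on the right, we obtain
\[
qD_i\le(1-s)p\int|\psi_i|^2d\lambda_p+sq\int|\psi_i|^2d\lambda_q .
\]
Since $\phi_w$ preserves $S$, we have $\sum|\psi_i|^2=r$ on $S$. Summing over $i$ we conclude that $Q(U_wf)\le rp/q+rs=d/\nu+rs$.
\end{proof}

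\section{A weak form of the inequality implies the sharp one}

In this section we combine Lemmas \ref{gap} and \ref{variation}.

\begin{theorem}\label{improve}
Let $0\le s_0<\eta(\nu)/r$. Suppose that for some $C<\infty$ and all $f\in H^q$,
\begin{equation}\label{weak}
\|f\|_{q,\nu}\le C\|f\|_p^{1-s_0}\|f\|_q^{s_0}.
\end{equation}
Then $\|f\|_{q,\nu}\le\|f\|_p$ for all $f\in H^p$.
\end{theorem}

\begin{proof}
Fix $s_0<s<\eta(\nu)/r$ and $\delta>0$, and put
\[
\Lambda(f)=\Bigl(\|f\|_p^p+\delta\|f\|_p^{p(1-s)}\|f\|_q^{ps}\Bigr)^{1/p},\qquad M=\sup_{0\ne f\in H^q}\frac{\|f\|_{q,\nu}}{\Lambda(f)} .
\]
We first show that $M$ is finite and attained. With $y=\|f\|_q/\|f\|_p\ge1$, the quotient is at most $C\delta^{-1/p}y^{s_0-s}$ by \eqref{weak}. So $M<\infty$, and $y$ stays bounded along a maximizing sequence $f_n$. If we normalize it by $\Lambda(f_n)=1$, the sequence is therefore bounded in $H^q$. By \eqref{point} we may assume that $f_n\to f$ locally uniformly. The Hardy norms are lower semicontinuous under this convergence, so $f\in H^q$ and $\Lambda(f)\le1$.

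Moreover, $\|f_n\|_{q,\nu}\to\|f\|_{q,\nu}$. In case (A) this holds because $(\alpha)_\m/(\nu)_\m\le(\alpha)_{m_1}/(\nu)_{m_1}\to0$ as $m_1\to\infty$. In case (B) it holds because $V_{f_n}\to V_f$ pointwise and $V_{f_n}\le\|f_n\|_q^q$. Hence $\|f\|_{q,\nu}=M>0$ and $f$ is a maximizer. We rescale it so that $\|f\|_{q,\nu}=1$.

Define $\beta\in(0,1)$ by $1-\beta=\|f\|_p^p/\Lambda(f)^p$. For $F\in H^q$ write $X=\|F\|_p^p/\|f\|_p^p$ and $Y=\|F\|_q^p/\|f\|_q^p$. By the maximality of $f$ and the inequality of arithmetic and geometric means,
\[
\|F\|_{q,\nu}^p\le\frac{\Lambda(F)^p}{\Lambda(f)^p}=(1-\beta)X+\beta X^{1-s}Y^s\le(1-\beta s)X+\beta sY .
\]
Thus Lemma \ref{variation} applies with $\beta s$ in place of $s$, and some $g=U_wf$ satisfies $Q(g)\le d/\nu+rs$. Lemma \ref{gap} now gives
\[
M=\frac1{\Lambda(f)}\le\frac1{\|f\|_p}=\frac1{\|g\|_p}\le C_\nu(rs).
\]
This bound does not depend on $\delta$. Letting $\delta\to0$ we get
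\begin{equation}\label{bounded}
\|F\|_{q,\nu}\le C_\nu(rs)\|F\|_p,\qquad F\in H^q .
\end{equation}

In particular \eqref{weak} holds with $s_0=0$. Repeating the argument, we obtain \eqref{bounded} for all small $s>0$, and hence with the constant $1$. For $f\in H^p$ we apply this to $F(z)=f(\rho z)$, let $\rho\to1$ and use Fatou's lemma.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{bergman}}\label{sproof}

Call $\nu>\nu_*$ \emph{good} if $\|f\|_{q,\nu}\le\|f\|_{p(\nu)}$ for all $f\in H^{p(\nu)}$. In this section we show that every $\nu>\nu_*$ is good.

Suppose first that $\nu$ is large, so that in both cases $\|\cdot\|_{q,\nu}$ is the norm of $L^q(\mu_\nu)$. Write $h=h(z,z)$. By \eqref{point} we have $|f|^qh^\nu\le\|f\|_p^q$ and $|f|^qh^\alpha\le\|f\|_q^q$. With $s_0=\gamma/(\nu-\alpha)$ these two bounds give
\[
|f|^qh^{\nu-\gamma}\le\|f\|_p^{q(1-s_0)}\|f\|_q^{qs_0}.
\]
Integrating over the bounded set $\Omega$ we get \eqref{weak}. As $\nu\to\infty$ we have $s_0\to0$, while $\eta(\nu)$ has a positive limit. So all large $\nu$ are good by Theorem \ref{improve}.

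Next, let $\nu_*<\nu_1<\nu<\nu_0$ with $\nu_0$ good, and write $\nu=(1-s_0)\nu_0+s_0\nu_1$. Then
\begin{equation}\label{step}
\|f\|_{q,\nu}\le C\|f\|_{q,\nu_0}^{1-s_0}\|f\|_{q,\nu_1}^{s_0}\le C\|f\|_{p(\nu)}^{1-s_0}\|f\|_q^{s_0}.
\end{equation}
The first step is H\"older's inequality. In case (A) it uses $(\nu)_\m\ge(\nu_0)_\m^{1-s_0}(\nu_1)_\m^{s_0}$, which holds for each linear factor separately. The second step uses \eqref{trivial}, the goodness of $\nu_0$ and the inequality $p(\nu_0)<p(\nu)$.

Let $\bar\nu\ge\nu_*$ be the least number such that all $\nu>\bar\nu$ are good, and assume that $\bar\nu>\nu_*$. Fix $\nu_1\in(\nu_*,\bar\nu)$ and take $\nu_0=\bar\nu+\delta$ with small $\delta>0$. For every $\nu\in[\bar\nu-\delta,\bar\nu]$ we have \eqref{step} with $s_0\le2\delta/(\bar\nu-\nu_1)$. Since $\eta$ is continuous and $\eta(\bar\nu)>0$, for small $\delta$ this is less than $\eta(\nu)/r$ on the whole interval. By Theorem \ref{improve} all these $\nu$ are good, which contradicts the choice of $\bar\nu$. Hence $\bar\nu=\nu_*$.

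Suppose now that $\nu>\nu_*$ and $\|f\|_{q,\nu}=\|f\|_p=1$. Since $\nu$ is good, \eqref{extremal} holds with $s=0$. By Lemmas \ref{variation} and \ref{gap}, some $U_wf$ is constant, that is, $f=c\,h(\cdot,w)^{-2\alpha/p}$. Conversely, both norms of $U_w1$ equal $1$.

In case (B) this proves Theorem \ref{bergman}. In case (A) the condition $\nu>\nu_*$ means that $p<p_\Omega$, so Theorem \ref{main} is proved for such $p$. For $f\in H^{p_\Omega}$ we use $\|f\|_p\le\|f\|_{p_\Omega}$ and let $p$ increase to $p_\Omega$ on the left-hand side of \eqref{HL}. \qed

\section{Proof of Corollary \ref{wehrl}}

In this section we realize $\mu_N$ as a projection of the boundary measure of a larger domain. Let $\Omega'$ be the domain of $r\times N$ matrices in the first case (where $r\le n$ and $\gamma=r+n$), and the domain of symmetric matrices of order $2N-1$ in the second. We mark the objects belonging to $\Omega'$ with a prime. Then $\alpha'=N$ and $p_{\Omega'}=2$.

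We place $\Omega$ in the upper left corner of $\Omega'$ and let $\pi$ be the projection onto this corner. On both domains the Jordan triple determinant is $\det(I-zw^*)$, so $h'(z,w)=h(\pi z,w)$ for $w\in\Omega$. Thus $f\mapsto f\circ\pi$ takes reproducing kernels to reproducing kernels, and is an isometry of $\mathcal H_\nu$ into $\mathcal H'_\nu$ for each $\nu\ge N$. For $\nu=N$ this says that the compactly supported measures $\pi_*\sigma'$ and $\mu_N$ have the same moments, so they coincide. Applying Theorem \ref{main} on $\Omega'$ to $f(\rho\,\pi z)$ and letting $\rho\to1$, we get
\begin{equation}\label{BB}
\|f\|_{2,2N/p}\le\|f\|_{p,N},\qquad0<p\le2 .
\end{equation}

Now let $\|f\|_{2,N}=1$, $H=h(z,z)^N$ and $u=|f|^2H$. By (ii) we have $u\le1$, and we may assume that $W(f)<\infty$. For $0<\eps\le\frac12$ put $p=2-2\eps$, $\kappa=2/p$ and $A=\int|f|^2H^\eps d\mu_N$. Then $\kappa-1=\kappa\eps$, and $A\to1$ as $\eps\to0$. Jensen's inequality for the measure $|f|^2d\mu_N$ gives
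\[
\|f\|_{2,2N/p}^p=\left(\frac{\int|f|^2H^{\kappa\eps}d\mu_N}{\int H^{\kappa\eps}d\mu_N}\right)^{1/\kappa}\ge A\left(\int H^{\kappa\eps}d\mu_N\right)^{-1/\kappa}=A+\eps W(1)+o(\eps).
\]
On the other hand,
\[
\|f\|_{p,N}^p-A=\int|f|^{2-2\eps}(1-u^\eps)\,d\mu_N\le\eps\int|f|^{2-2\eps}\log\frac1u\,d\mu_N=\eps W(f)+o(\eps).
\]
Here we used dominated convergence: the last integrand is at most $|f|^2\log\frac1u$ where $|f|\ge1$, and at most $1+\log\frac1H$ elsewhere. Inserting both estimates into \eqref{BB} and letting $\eps\to0$, we obtain $W(1)\le W(f)$. \qed

\end{document}
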